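# Open tori in cluster varieties and exact Lagrangian fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shende, Treumann, Williams and Zaslow showed that certain exact Lagrangian fillings of a Legendrian link give cluster charts on its moduli space of sheaves. We treat arbitrary graded exact fillings. For positive braid closures, positroid links and rank two irregular Stokes links, every such filling determines a complete cluster structure, and any two fillings are related by Laurent polynomials with nonnegative integer coefficients. If the quiver is mutation-acyclic or has a dense g-vector fan, every filling gives a standard cluster chart. In particular, up to equivalence of sheaf quantizations, the $(2,n)$ torus link has exactly the Catalan number of fillings and the $(3,5)$ torus knot has exactly 25080. These results follow from theorems about all open algebraic tori in a cluster variety.

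## 1. Introduction

### 1.1. Setting

We work over $\mathbb C$. Let $\Lambda\subset T^\infty\Sigma$ be a union of positive braids placed around a finite set $\sigma$ of punctures of a closed oriented surface, as in [STWZ, §3]. Let $\mathcal M(\Lambda)$ be the stack of sheaves of microlocal rank one along $\Lambda$ that vanish at $\sigma$.

A *filling* is an embedded exact Lagrangian $L\subset T^*(\Sigma\smallsetminus\sigma)$, conical at infinity with boundary $\Lambda$, with a grading that extends the zero Maslov potential. Sheaf quantization gives an open embedding $\mathrm{Loc}_1(L)\hookrightarrow\mathcal M(\Lambda)$ [STWZ, §§2.3–2.4]. We call two fillings *sheaf-equivalent* if these embeddings have the same image. Hamiltonian isotopic fillings are sheaf-equivalent.

We consider three families.

- **(I)** There is one puncture on $S^2$, with braid $\gamma\Delta$. Here $\Delta$ is the half twist and $\gamma$ has Demazure product $w_0$. The case $\gamma=\beta\Delta$ covers the rainbow closure $\Lambda_\beta\subset\mathbb R^3$ of every positive braid $\beta$ [STWZ, §6].
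- **(II)** $\Lambda$ is the braid of a positroid stratum [STWZ, §3.2].
- **(III)** $\Sigma$ has any genus, and the braids have two strands and $k_i\ge1$ crossings. We require $\sum k_i\geq2$, and $k_1\ge4$ for a once-punctured sphere. These links give rank two wild character varieties.

In each case there is a torus torsor $X\to\mathcal M(\Lambda)$ such that $X$ is affine and $\mathcal O(X)$ has a standard cluster structure, with mutable quiver $Q$ (see §6). Write $T_L\subset X$ for the preimage of $\mathrm{Loc}_1(L)$.

### 1.2. Previously known results

The main theorem of [STWZ] says that the conjugate fillings of alternating representatives related by square moves give a *partial* cluster structure. It implies lower bounds, such as the Catalan number of fillings for the $(2,n)$ torus link. Later work went much further.

- Complete cluster structures were built from admissible fillings and from weaves [GSW, CW], and then on all braid varieties [CGGLSS, GLSS].
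- Casals and Gao found links with infinitely many fillings [CG1]. They then proved that for $\Lambda_\beta$ every cluster torus comes from a filling [CG2]; see also [Ca2, Theorem D].
- Casals and Li constructed regular functions from fillings equipped with a system of Lagrangian compressing disks [CL].

These results concern fillings of a special form or with extra structure. Casals conjectured that *all* fillings are classified by cluster seeds [Ca1, §5]. Such a classification is known for the unknot [EP] and the Hopf link [Th]. In [CG2], fillings are observed to give cluster seeds "in all known cases". I know of no earlier proof of this for arbitrary fillings, even for the family of $(2,n)$ torus links.

### 1.3. New results

**Theorem 1.** *Let $\Lambda$ belong to (I), (II) or (III), and let $L$ be any filling.*

*(a) $T_L$ is the torus of a seed $s_L$ whose upper cluster algebra is $\mathcal O(X)$. In particular, all iterated mutations of $s_L$ give open tori in $X$.*

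*(b) After scaling by constants, the variables of $s_L$ are theta functions of the standard cluster structure. With this scaling, for any other filling $L'$, the variables of $s_{L'}$ are Laurent polynomials with nonnegative integer coefficients in those of $s_L$.*

*(c) If $Q$ is mutation equivalent to an acyclic quiver, or has a dense g-vector fan, then $T_L$ is a standard cluster torus.*

**Corollary 2.** *The map $L\mapsto T_L$ is a bijection from sheaf-equivalence classes of fillings to clusters in the following cases.*

1. *$\Lambda=\Lambda_\beta$ and $Q$ is mutation-acyclic, whether of finite, affine or wild type.*
2. *$\Lambda=\Lambda_\beta$ is the $(3,6)$ or the $(4,4)$ torus link.*
3. *$\Lambda$ belongs to (III). Here the clusters are the triangulations of the associated marked surface.*

*In particular, the ADE links have exactly the following numbers of classes.*

| $A_{n-1}$: the $(2,n)$ link | $D_n$ | $E_6$: the $(3,4)$ knot | $E_7$ | $E_8$: the $(3,5)$ knot |
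|---|---|---|---|---|
| $\frac1{n+1}\binom{2n}{n}$ | $\frac{3n-2}{n}\binom{2n-2}{n-1}$ | 833 | 4160 | 25080 |

The existence of these fillings was known. The new assertion is that there are no other classes.

Theorem 1 follows from three algebraic theorems. A *seed* consists of free generators $x_1,\dots,x_d$ of a field $K$ over $\mathbb C$, and a $d\times n$ integer matrix $B$ whose top $n\times n$ block is the skew-symmetric matrix of a quiver $Q$. The frozen variables $x_{n+1},\dots,x_d$ are inverted. Let $U$ be the upper cluster algebra.

Throughout, we assume that $B$ has *really full rank*: the map $B:\mathbb Z^n\to\mathbb Z^d$ is injective with torsion-free cokernel. A *chart* is any open subscheme of $\operatorname{Spec}U$ isomorphic to $(\mathbb C^*)^d$. No compatibility with the cluster structure is assumed.

**Theorem A.** *Every chart is the torus of a seed of really full rank whose upper cluster algebra is $U$.*

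**Theorem B.** *Suppose $Q$ has a reddening sequence. On every chart, the variables of the seed in Theorem A are constant multiples of theta functions. Every theta function is a Laurent polynomial in these theta functions, with nonnegative integer coefficients.*

**Theorem C.** *If $Q$ is mutation-acyclic or has a dense g-vector fan, then every chart is a cluster torus.*

By [PY, Corollary 1.2], a connected mutation-finite quiver has a dense g-vector fan unless it has type $X_6$ or $X_7$, comes from a once-punctured closed surface, or is a Kronecker quiver with at least three arrows. The last of these is acyclic. Some hypothesis is needed in Theorem C, because the once-punctured torus gives two inequivalent cluster structures on one variety [Zh].

We do not prove that sheaf-equivalent fillings are Hamiltonian isotopic. We also leave open whether Theorem 1(c) holds for every braid. Theorem B and the acyclic half of Theorem C use the valuative independence theorem of the preprint [CMMM]. Theorem A and the dense half of Theorem C, and hence the table above, do not.

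The use of boundary valuations, and the view of mutation as a blow-up, come from Gross–Hacking–Keel [GHK]. The two-form below is that of Gekhtman–Shapiro–Vainshtein [GSV].

## 2. The cone of a chart

### 2.1. Coordinates

Put $M=\mathbb Z^d$. Let $b_k\in M$ be the $k$th column of $B$, and set $y_k=x^{b_k}$. This monomial does not involve $x_k$. Define
$$R=\mathbb C[x_1^{\pm1},\dots,x_d^{\pm1}],\qquad R_k=\mathbb C[x_j^{\pm1}:j\ne k][u_k^{\pm1}],\qquad u_k=\frac{1+y_k}{x_k}.$$
Thus $R_k$ is the Laurent ring of the seed mutated at $k$. Since $B$ has full rank, $U=R\cap R_1\cap\dots\cap R_n$ [BFZ, Corollary 1.9].

The vector $b_k$ is primitive, so $1+y_k$ is prime in $R_k$. Let $\nu_k$ be the corresponding valuation. Then $\nu_k(x_j)=\delta_{jk}$. Since $R\subset R_k[(1+y_k)^{-1}]$, we obtain
$$U=\{h\in R:\ \nu_k(h)\ge0\text{ for }1\le k\le n\}.\tag{1}$$

It follows that $U$ is factorial, a fact known from [CKQ]. Indeed, multiply each irreducible $p\in R$ by a monomial so that all $\nu_k(p)=0$. By (1), a product $c\,x^m\prod p_i$ lies in $U$ exactly when $m_1,\dots,m_n\ge0$. So the primes of $U$ are $x_1,\dots,x_n$ and the normalized $p$, and the units are constants times frozen monomials. The valuation of each prime is that of a divisor on $\operatorname{Spec}R$ or on some $\operatorname{Spec}R_k$.

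**Lemma 3.** *For every chart $V$ there are pairwise nonassociate primes $f_1,\dots,f_n\in U$ such that $V=\{f_1\cdots f_n\ne0\}$. Putting $f_j=x_j$ for $j>n$, we have $\mathcal O(V)=\mathbb C[f_1^{\pm1},\dots,f_d^{\pm1}]$.*

*Proof.* Write $V$ as a finite union of sets $\{h_i\neq0\}$, and let $f=\gcd(h_i)$. Then $\mathcal O(V)=\bigcap U[1/h_i]=U[1/f]$. As $V$ is affine, $V=\{f\ne0\}$.

The group $U[1/f]^\times/\mathbb C^*$ is freely generated by the frozen variables and the prime factors of $f$. It is also the character lattice of $V$, which has rank $d$. Both assertions follow. ∎

A *regular monomial* of $V$ is a monomial $f^m$ with $m_1,\dots,m_n\ge0$. It belongs to $U$.

### 2.2. Forms and valuations

By a *divisor* we mean a prime divisor on a smooth variety with function field $K$, identified with its valuation. If $t$ is a uniformizer of a divisor $w$, then $d\log h-w(h)\,d\log t$ is regular along $w$. So any wedge product of forms $d\log h$ has at most a logarithmic pole along every divisor.

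Extend $B$ to a skew-symmetric $d\times d$ integer matrix $\widehat B=(b_{ij})$, and put
$$\Omega=\bigwedge_{i}d\log x_i,\qquad \omega=\frac12\sum_{i,j}b_{ij}\,d\log x_i\wedge d\log x_j.$$
The terms of $\omega$ that involve $x_k$ sum to $d\log y_k\wedge d\log x_k$. Substituting $x_k=(1+y_k)/u_k$ shows that both forms also have constant coefficients in the logarithmic coordinates of $R_k$. Therefore:

$$\text{along every prime of }U,\ \ \Omega\text{ has order }0\text{ and }\omega\text{ is regular.}\tag{2}$$

**Lemma 4.** *On every chart,*
$$\Omega=c\bigwedge_i d\log f_i,\qquad \omega=\frac12\sum_{i,j}b'_{ij}\,d\log f_i\wedge d\log f_j,$$
*where $c\in\mathbb C^*$ and $\widehat B'=(b'_{ij})$ is a constant skew-symmetric matrix.*

*Proof.* By (2), both forms are regular on $V$. They have at most logarithmic poles along the boundary $D$ of $V\subset(\mathbb P^1)^d$. So they are global sections of exterior powers of $\Omega^1(\log D)$, which is the trivial bundle with frame $d\log f_i$. ∎

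Let $\mathcal V$ be the set of divisors along which $\Omega$ has a pole.

**Lemma 5** (cf. [GHK, §1]). *For every chart $V$, the set $\mathcal V$ consists exactly of the monomial valuations*
$$\sum_m c_mf^m\longmapsto\min_{c_m\ne0}\langle v,m\rangle,\qquad v\in\mathbb Z^d\text{ primitive}.$$

*Proof.* These valuations are the toric boundary divisors of $V$, so they lie in $\mathcal V$ by Lemma 4.

Conversely, let $w\in\mathcal V$. Choose monomial coordinates $z_i$ on $V$ with $w(z_1)=a\ge0$ and $w(z_j)=0$ for $j>1$. The residue of $\Omega$ along $w$ is a constant multiple of $a\,d\log\bar z_2\wedge\dots\wedge d\log\bar z_d$. It is nonzero, so $a>0$ and the residues $\bar z_j$ are algebraically independent. Hence $w$ vanishes on every nonzero Laurent polynomial in $z_2,\dots,z_d$. It follows that $w=a\cdot\operatorname{ord}_{z_1}$, and then $a=1$. ∎

**Lemma 6.** *Let $f$ be a monomial of a chart $V$, and let $0\neq h\in U$. If $w(h)\ge w(f)$ for all $w\in\mathcal V$, then $h/f$ is constant.*

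*Proof.* The function $h/f$ is a Laurent polynomial on $V$. By Lemma 5, each of its exponents pairs nonnegatively with every primitive $v$, so is zero. ∎

### 2.3. Leading exponents

Fix a translation-invariant total order on $M$ in which every $b_k$ is positive. This is possible because the $b_k$ are independent. For $0\ne h\in R$, let $g(h)$ be the least exponent in $h$. The map $g$ extends to a valuation of $K$ with value group $M$ and residue field $\mathbb C$.

For a chart $V$, scale each $f_i$ so that its least term has coefficient 1. Let $G$ be the matrix with columns $g(f_i)$, and let $G_0$ be its upper left $n\times n$ block. Let $B'$ consist of the first $n$ columns of $\widehat B'$.

**Lemma 7.** *We have $G\in GL_d(\mathbb Z)$ and $B=GB'G_0^{\mathsf T}$. In particular, $B'$ is an integer matrix of really full rank.*

*Proof.* Put $J_{ai}=(x_a/f_i)\,\partial f_i/\partial x_a$. The entries of $J$ lie in the valuation ring of $g$, and the residue of $J$ is $G$. By Lemma 4, $\det J$ is a nonzero constant and $\widehat B=J\widehat B'J^{\mathsf T}$. Taking residues gives
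$$\det G\ne0,\qquad \widehat B=G\widehat B'G^{\mathsf T}.$$

Distinct monomials $f^m$ therefore have distinct values $Gm$, so
$$g\Big(\sum c_mf^m\Big)=\min_{c_m\ne0}Gm.\tag{3}$$
Thus the value group $M$ of $K$ equals $G\mathbb Z^d$, and $G$ is unimodular. The first $n$ rows of $G$ are $(G_0\ \ 0)$, so $G_0$ is unimodular too. Now take the first $n$ columns of $\widehat B=G\widehat B'G^{\mathsf T}$. ∎

Define the *cone* of $V$ to be
$$C_V=G\big(\mathbb R_{\ge0}^n\times\mathbb R^{d-n}\big)\subset M_{\mathbb R}.$$
Its lattice points are the values of $g$ on the regular monomials of $V$. It is the preimage of $G_0\mathbb R^n_{\ge0}$ under the projection $\pi:M_{\mathbb R}\to\mathbb R^n$.

**Proposition 8.** *If the interiors of $C_V$ and $C_{V'}$ meet, then $V=V'$.*

*Proof.* Choose a lattice point $p$ interior to both cones. Let $f$ and $f'$ be the regular monomials of $V$ and $V'$ with $g(f)=g(f')=p$. All their nonfrozen exponents are positive, so $V=\{f\ne0\}$ and $V'=\{f'\ne0\}$.

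Expand $f'$ in the coordinates of $V$. By (3), the monomial $f$ occurs in this expansion. Lemma 5 for $V$ then gives $w(f)\ge w(f')$ for all $w\in\mathcal V$. Lemma 6 for $V'$ shows that $f/f'$ is constant. Hence $V=V'$. ∎

Every cluster variable has the form $x^{p}F(y_1,\dots,y_n)$, where $\pi(p)$ is its g-vector and $F$ is a polynomial with constant term 1 [FZ4, Corollary 6.3; DWZ]. So the cone of a cluster torus is the preimage under $\pi$ of its g-vector cone.

**Proof of Theorem C for a dense g-vector fan.** The interior of $C_V$ is a nonempty open set. By density it meets the cone of some cluster torus, and hence the interior of that cone. Apply Proposition 8. ∎

## 3. Proof of Theorem A

We use the following estimate. Let a divisor $\mu$ have a center of codimension $e$ on a smooth affine variety with function field $K$. Let $t_1,\dots,t_e$ be regular parameters at the generic point of the center, and let $\eta$ generate the top-degree forms there. Then
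$$\operatorname{ord}_\mu\eta\ \ge\ \mu(t_1)+\dots+\mu(t_e)-1\ \ge\ e-1.\tag{4}$$
To see this, complete the $t_i$ by units to local étale coordinates. Then $\eta$ is a unit times $t_1\cdots t_e\bigwedge_i d\log t_i$, and the wedge product has at most a simple pole. If $e=1$, then $\mu$ is the center itself and $\operatorname{ord}_\mu\eta=0$.

Fix a chart $V$ and an index $k\le n$. Let $\mu_k$ be the valuation of the prime $f_k\in U$, so that $\mu_k(f_j)=\delta_{jk}$. Put $A=\mathbb C[f_j^{\pm1}:j\ne k]$.

*Step 1: $\mu_k$ is a divisor on a neighboring torus.* The valuation $\mu_k$ has a center on $\operatorname{Spec}A[f_k]$, contained in $\{f_k=0\}$. By Lemma 4, the form $\eta=f_k\Omega$ generates the top-degree forms on this variety. By (2), $\operatorname{ord}_{\mu_k}\eta=1$.

By (4) and the remark after it, the center has codimension two. Its ideal is therefore $(f_k,P)$ for an irreducible $P\in A$. Applying (4) to these parameters gives $\mu_k(P)=1$.

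Set $u=P/f_k$. Then $\mu_k(u)=0$, so $\mu_k$ has a center on the torus $\operatorname{Spec}A[u^{\pm1}]$. This center lies in $\{P=0\}$. The form $\Omega$ generates the top-degree forms on this torus and has order zero along $\mu_k$. By (4), the center has codimension one. Thus $\mu_k$ is the divisor $\{P=0\}$ of $\operatorname{Spec}A[u^{\pm1}]$.

*Step 2: $P$ is a binomial.* Let $y'_k=f^{b'_k}\in A$, where $b'_k$ is the $k$th column of $B'$. Substituting $f_k=P/u$ in Lemma 4 gives
$$\omega=d\log y'_k\wedge d\log P+(\text{a form regular on }\operatorname{Spec}A[u^{\pm1}]).$$
By (2), the residue of $\omega$ along $\{P=0\}$ vanishes. So $y'_k$ is a nonzero constant $c_k$ on this hypersurface, and $P$ divides $y'_k-c_k$. By Lemma 7, $b'_k$ is primitive, so $y'_k-c_k$ is irreducible. Hence $P$ is a unit times $y'_k-c_k$.

*Step 3: the seed.* The $b'_k$ are independent, so we can scale $f_1,\dots,f_d$ by constants to make every $c_k=-1$. Consider the seed $s'=((f_i),B')$. By Steps 1 and 2, its valuations $\nu_k$ from §2.1 are the $\mu_k$. Formula (1) for $s'$ identifies its upper cluster algebra with
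$$\{h\in U[1/(f_1\cdots f_n)]:\ \mu_k(h)\ge0\text{ for all }k\}.$$
This ring is $U$, because $U$ is factorial. ∎

## 4. Proof of Theorem B

Assume that $Q$ has a reddening sequence. We use the following results.

**(T1)** The theta functions $\vartheta_p$, $p\in M$, form a basis of $U$. Each is $x^p$ times a polynomial in the $y_k$ with constant term 1 [GHKK, Theorem 0.3 and Proposition 0.14; Qi, Appendix A].

**(T2)** The cluster scattering diagram in $M_{\mathbb R}$ can be chosen so that each wall is a codimension one convex cone $\mathfrak d\subset\alpha^\perp$ with function $(1+x^{B\alpha})^c$. Here $0\ne\alpha\in\mathbb Z_{\ge0}^n$ pairs with $M_{\mathbb R}$ through $\pi$, and $c$ is a positive integer [GHKK, Theorem 1.13].

**(T3)** The coefficient of $\vartheta_r$ in $\vartheta_p\vartheta_q$ is a count of pairs of broken lines, with positive integer weights. The two lines have initial exponents $p$ and $q$, have final exponents summing to $r$, and end at a fixed generic point sufficiently near $r$ [GHKK, Definition-Lemma 6.2 and Proposition 6.4].

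**(T4)** (Valuative independence.) For every monomial valuation $w$ of $R$ and every finite sum,
$$w\Big(\sum c_p\vartheta_p\Big)=\min_{c_p\ne0}w(\vartheta_p)$$
[CMMM, Theorems 1.1 and 1.4].

We return to the normalization of the $f_i$ in §2.3. Let $f$ be a regular monomial of $V$, and write $f=\sum c_p\vartheta_p$. By (T4) and Lemma 5, each $\vartheta_p$ that occurs satisfies $w(\vartheta_p)\ge w(f)$ for all $w\in\mathcal V$. By Lemma 6, it is a constant multiple of $f$. Comparing least terms gives
$$f=\vartheta_{g(f)}.\tag{5}$$
In particular, each $f_i$ is a theta function.

Now take any $\vartheta_p$. Choose a regular monomial $f$ such that every term in the expansion of $f\vartheta_p$ on $V$ is a regular monomial. By (5), this is also the expansion of $\vartheta_{g(f)}\vartheta_p$ in theta functions. Its coefficients are nonnegative integers by (T3). Dividing by $f$ proves Theorem B. ∎

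**Proposition 9.** *If $Q$ has a reddening sequence, no wall meets the interior of $C_V$.*

*Proof.* By (5), $\vartheta_p\vartheta_q=\vartheta_{p+q}$ for all $p,q\in C_V\cap M$.

Suppose that a wall $\mathfrak d\subset\alpha^\perp$ meets the interior. Put $b=B\alpha\ne0$. Skew-symmetry gives $\langle\alpha,b\rangle=0$. Choose an open convex cone $W\subset C_V$ with $\emptyset\ne W\cap\alpha^\perp\subset\mathfrak d$. Then choose $p,q\in W\cap M$ with
$$\langle\alpha,p\rangle>0>\langle\alpha,p+q\rangle.$$
After multiplying $p$ and $q$ by a large integer, we may assume that $p+b\in W$. Put $r=p+q+b\in W$, and take a generic point $z$ near $r$.

The ray $z+\mathbb R_{>0}(p+b)$ stays in $W$ and crosses $\alpha^\perp$ at a generic point $z_0$ of $\mathfrak d$. Consider the path that comes from infinity to $z_0$ with velocity $-p$ and then continues to $z$ with velocity $-(p+b)$. It is a broken line with one bend. Indeed, by (T2), crossing the walls at $z_0$ sends $x^p$ to a series that contains $x^{p+b}$ with positive coefficient.

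Pair this line with the straight broken line of exponent $q$ ending at $z$. By (T3), $\vartheta_r$ occurs in $\vartheta_p\vartheta_q$. This is a contradiction, since $r\ne p+q$. ∎

## 5. Proof of Theorem C in the acyclic case

Mutation preserves $U$, the set of cluster tori, and really full rank. So we may assume that $Q$ is acyclic. It then has a reddening sequence.

Let $Z\subset\mathbb R^n$ be the set of $\theta$ for which $Q$ has a nonzero $\theta$-semistable representation. We use two known results. They hold for $Q$ or its opposite according to convention, and this choice does not affect the argument.

**(A1)** Every wall lies in $\pi^{-1}(Z)$. At a general point $\theta$ of a hyperplane $\alpha^\perp$, with $\alpha$ primitive and $\alpha_i>0$, a positive power of the wall function is the generating series of Euler characteristics of the moduli spaces of $\theta$-semistable representations framed at $i$. This is due to Reineke; see [GHKK, Proposition 8.28] and [Br, Theorems 1.3 and 1.5]. A framing is a vector at vertex $i$ that lies in no proper subrepresentation of $\theta$-weight zero. These moduli spaces are smooth and projective and have no odd cohomology [ER].

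**(A2)** The components of $\mathbb R^n\smallsetminus\overline Z$ are the interiors of the cones of two-term silting complexes [As, Theorem 3.17]. For an acyclic quiver, any two such complexes are connected by mutations [AIR, §§3–4; BMRRT, §3]. So any two of these cones are joined by a chain in which consecutive cones share a facet.

Let $V$ be a chart, and let $O_V$ be the interior of $\pi(C_V)$. We claim that $O_V\cap Z=\emptyset$.

Otherwise, taking a Jordan–Hölder factor, we find a representation $E$ that is stable for some $\theta\in O_V$. Within $(\dim E)^\perp$, stability of $E$ is given by finitely many strict inequalities. So we may take $\theta$ general in this hyperplane. Any nonzero vector at a vertex of $E$ is a framing. One of the framed moduli spaces of nonzero dimension vector is therefore nonempty, and has positive Euler characteristic. By (A1), the wall function at $\theta$ is nontrivial. This contradicts Proposition 9 and proves the claim.

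Since $O_V$ is open and connected, it lies in a single component of $\mathbb R^n\smallsetminus\overline Z$.

It remains to recall why each component is the interior of a g-vector cone. The interior of a g-vector cone avoids $Z$ by the claim. Its facets lie in walls [GHKK, Theorem 2.13], hence in $Z$. So it is one of the cones in (A2). By cluster mutation, each of its facets is shared with another g-vector cone. The connectedness in (A2) now shows that all the cones in (A2) are g-vector cones.

Thus the interior of $C_V$ meets the interior of the cone of a cluster torus. Proposition 8 finishes the proof. ∎

## 6. Fillings

### 6.1. A filling gives a chart

**Lemma 10.** *Let $X\to\mathcal M(\Lambda)$ be a torsor under a torus $H$, where $X$ is a variety. For every filling $L$, the open subset $T_L\subset X$ is isomorphic to a torus.*

*Proof.* A graded filling is orientable. Hence $\mathrm{Loc}_1(L)\cong T_0\times B\Gamma$, where $T_0=H^1(L;\mathbb C^*)$ and $\Gamma=H^0(L;\mathbb C^*)$ are tori. Since $\operatorname{Pic}T_0=0$, every $H$-torsor on this stack is induced by a homomorphism $\Gamma\to H$. Its total space is $T_0\times[H/\Gamma]$. As $T_L$ is a scheme, the homomorphism is injective, and $H/\Gamma$ is a torus. ∎

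We now exhibit $X$ for each family. In each case we check that $\mathcal O(X)$ is an upper cluster algebra of really full rank with a reddening sequence.

### 6.2. Families (I) and (II)

In family (I) with $k$ strands, $\mathcal M(\Lambda)$ parametrizes cyclic sequences of flags in $\mathbb C^k$ modulo $GL_k$, with consecutive relative positions given by the letters of $\gamma\Delta$ [STZ, §6]. The factor $\Delta$ says exactly that the flags at the two ends of $\gamma$ are opposite. The group $GL_k$ acts transitively on opposite pairs, with stabilizer the diagonal torus $H$. Hence
$$\mathcal M(\Lambda)=[X(\gamma)/H],$$
where $X(\gamma)$ is the braid variety. It is affine, and its coordinate ring is a skew-symmetric cluster algebra equal to its upper cluster algebra. This algebra has really full rank and a reddening sequence [CGGLSS, Theorem 1.1 and §§7–8; GLSS].

For $\gamma=\beta\Delta$, the quiver is the brick quiver of $\beta$ [GSW, CGGLSS]. For example, for $\beta=s_1^as_2s_1^bs_2^c$ it is a tree with three arms, of lengths $a-1$, $b-1$ and $c$. So Corollary 2(1) includes infinitely many wild types.

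In family (II), take $X$ to be the positroid stratum. It is the moduli space of sheaves with trivialized rank one boundary stalks, and so is a torus torsor over $\mathcal M(\Lambda)$ [STWZ, §3.2]. It is isomorphic to an open Richardson variety [KLS], hence to a braid variety [CGGLSS]. The same results therefore apply.

### 6.3. Family (III)

This is the $GL_2$ version of the lambda-length construction of [FG]. Remove disks around $\sigma$ to obtain a surface $S$, and mark $k_i$ points on its $i$th boundary component. Let $m=\sum k_i$, and let $r$ be the rank of the free group $\pi_1(S)$.

A point of $\mathcal M(\Lambda)$ is a rank two local system $\mathcal E$ on $S$ with a line at each marked point, such that the lines at the two ends of each boundary edge are transverse. Define $X$ by also choosing a nonzero vector $v_p$ in each line.

With a basis of one fiber, these data form a principal open subset of $GL_2^r\times(\mathbb C^2)^m$. The two vectors of a fixed boundary edge form a basis, so this open subset is $GL_2\times X$. Thus $X$ is an irreducible affine variety.

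An arc $a$ from $p$ to $q$ carries the flat section $\lambda_{pq}=v_p\wedge v_q$ of $\det\mathcal E$. Dividing by the section of the fixed boundary edge, transported along a chosen path, gives a function $x_a$ on $X$. We take as frozen variables the functions of the other $m-1$ boundary edges and $r$ basic holonomies of $\det\mathcal E$. They are units.

For a triangulation $\tau$, let $T_\tau$ be the locus where $x_a\ne0$ for all its $n$ interior arcs. Three nonzero pairwise wedge products determine three vectors in a plane with given determinant line, uniquely up to unique isomorphism. Gluing triangles along the resulting bases shows that $T_\tau$ is a torus. Its coordinates are the $x_a$ and the frozen variables.

If $a$ is the diagonal $13$ of a quadrilateral $1234$, its cross-ratio $y_a$ satisfies
$$y_a=\frac{\lambda_{12}\lambda_{34}}{\lambda_{14}\lambda_{23}},\qquad \lambda_{13}\lambda_{24}=\lambda_{14}\lambda_{23}(1+y_a).\tag{6}$$
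Thus $y_a=\pm x^{b_a}$, where the $b_a$ are the columns of a matrix $B$ whose quiver is that of $\tau$.

The cross-ratios are coordinates on the corresponding chart of framed $PGL_2$ local systems [FG]. Lifting such a system to $GL_2$ and choosing the vectors is a nonempty connected family of choices. So the monomial map $(y_a):T_\tau\to(\mathbb C^*)^n$ is surjective with connected fibers. This means that $B$ has really full rank. Scaling the coordinates to remove the signs gives a seed.

Under a flip, cross-ratios obey the same mutation rule as the monomials $x^{b_a}$ of a seed [FG; FZ4, §3]. By (6) and induction, every cluster consists of the functions $x_a$ of the corresponding triangulation, up to constants and frozen monomials. All cluster variables are therefore regular on $X$, and the cluster tori are the open sets $T_\tau$. Hence $\mathcal O(X)$ lies between the cluster algebra and the upper cluster algebra.

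These two algebras coincide, because an unpunctured surface with at least two marked points is locally acyclic [Mu]. Finally, clusters correspond to triangulations [FST], the quiver has a reddening sequence [Mi], and its g-vector fan is dense [PY].

### 6.4. Proofs of the main results

**Proof of Theorem 1.** By Lemma 10 and §§6.2–6.3, $T_L$ is a chart of an upper cluster algebra of really full rank with a reddening sequence. Theorems A, B and C give (a), (b) and (c) respectively. For the last assertion of (b), apply Theorem B on $T_L$ to the theta functions that are the variables of $s_{L'}$. ∎

**Proof of Corollary 2.** Two fillings are sheaf-equivalent exactly when their tori $T_L$ agree. Distinct clusters have distinct g-vector cones [DWZ], and hence distinct tori.

Theorem 1(c) applies in all three cases. In case 2, the quivers have types $E_8^{(1,1)}$ and $E_7^{(1,1)}$, whose g-vector fans are dense [PY]. So every $T_L$ is a cluster torus.

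Conversely, in cases 1 and 2 every cluster torus comes from a filling, by [CG2, Theorem 1.1]. See [Ca2, Theorem D] for the formulation with braid varieties.

In case 3, let $L$ be the conjugate filling associated to a triangulation $\tau$ in [STWZ, §5.1]. Along each interior arc, an alternating sheaf consists of two rank one pieces. The Reidemeister II move that restores the braids identifies $\mathcal E$ with their direct sum, and the summands are the lines at the two ends of the arc. Thus $T_L\subset T_\tau$. By Lemma 3, the complement of every chart consists of exactly $n$ prime divisors, so $T_L=T_\tau$.

The table lists the numbers of clusters in finite type [FZ2]. ∎
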